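\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}

\setlist[enumerate]{itemsep=4pt, topsep=4pt, label=\textup{(\roman*)}}
\setlist[itemize]{itemsep=4pt, topsep=4pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\Herm{\operatorname{Herm}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\Irr{\operatorname{Irr}}
\def\Isom{\operatorname{Isom}}
\def\N{\operatorname{N}}
\def\sgn{\operatorname{sgn}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\cusp{\mathrm{cusp}}
\def\GL{\mathrm{GL}}
\def\U{\mathrm{U}}
\def\tU{\widetilde{\mathrm{U}}}
\def\WD{\mathit{WD}}
\def\CC{\mathbb{C}}
\def\bS{\mathbb{S}}
\def\VV{\mathbb{V}}
\def\WW{\mathbb{W}}
\def\ZZ{\mathbb{Z}}
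\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fg{\mathfrak{g}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}

\title{Endoscopic theta correspondences and Prasad's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Following Ginzburg and Jiang, one attaches to a conjugate self-dual supercuspidal representation $\tau$ of $\GL_a$ a family of correspondences between $p$-adic unitary groups, of which the theta correspondence is the case $a=1$.
We determine the correspondences $\U(n) \to \U(n)$ and $\U(n) \to \U(n+a)$ for all $\tau$, all $n$ and all irreducible representations: they satisfy Howe duality, an epsilon dichotomy, and the analogs of both conjectures of D.~Prasad.
The proof combines a generalization of Kudla's filtration with the local Gross--Prasad conjecture.
\end{abstract}

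\maketitle

\section{\textbf{Introduction}}

In \cite{p1}, \cite{p2}, D.~Prasad predicted how the local theta correspondence in (almost) equal rank reads in terms of the local Langlands correspondence. For unitary groups, this was confirmed by Gan--Ichino \cite{gi}.
The answer involves one auxiliary character. We show that this character may be replaced by a supercuspidal representation of a general linear group of any size.

\subsection{Prasad's conjectures}

Let $E/F$ be a quadratic extension of nonarchimedean local fields of characteristic $0$.
An irreducible representation of a unitary group $\U(n)$ is labelled by an $L$-parameter $\phi$ and a character $\eta$ of its component group $S_\phi$. We think of $\eta$ as a collection of signs $\eta(\alpha)$ attached to summands $\alpha$ of $\phi$.
Up to a twist, the theta correspondence depends on a conjugate self-dual character $\chi$ of $E^\times$, and by \cite{gi0}, \cite{gi}:
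\begin{itemize}
\item the lift from $\U(n)$ to $\U(n)$ preserves $\phi$ and multiplies $\eta(\alpha)$ by the root number of $\alpha \otimes \chi^{-1}$;
\item the lift from $\U(n)$ to $\U(n+1)$ sends $\phi$ to $\phi \oplus \chi$ and preserves $\eta$.
\end{itemize}
Both rules still make sense when $\chi$ is replaced by an irreducible conjugate self-dual representation $\tau$ of the Weil group $W_E$, of dimension $a$.
The second one then refines the endoscopic transfer from $\U(n) \times \U(a)$ to $\U(n+a)$ to individual representations.
One would like to know whether these rules are realized by an explicit kernel, as they are by the Weil representation when $a=1$.

\subsection{Endoscopic theta correspondences}

In the global setting, candidates for such kernels were introduced by Ginzburg \cite{g} and, in general, by Jiang \cite{j}, whose program is called the $(\tau,b)$-theory.
Their local versions, which we extend to all pure inner forms and to $b \le 0$, are as follows.
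Assume that $a \ge 2$, and let $V$ and $W$ be Hermitian spaces with
\[ \dim V = n, \qquad \dim W = n + ab. \]
Each unitary group in $a(n+b)$ variables has an irreducible representation $\Omega$ attached to the $A$-parameter $\tau \boxtimes \mathrm{Sym}^{n+b-1}$.
Its generalized Whittaker module for the partition $[(a-1)^n, 1^{n+ab}]$ is a representation $\K_{V,W}$ of $\tU(V) \times \tU(W)$; see \S\ref{s:kernel}.
Here $\tU(V)$ is a double cover of $\U(V)$, whose only role is to eliminate choices of splitting characters.
For an irreducible representation $\pi$ of $\tU(V)$, we define its big lift as the space of coinvariants
\[ \Theta_{V,W}(\pi) = (\K_{V,W} \otimes \pi)_{\tU(V)}. \]

\subsection{Purpose of this paper}

With the normalizations of \S\ref{s:llc}, our main result is:

\begin{thm} \label{t:main}
Let $b \in \{0,1\}$, and let $\pi = \pi(\phi,\eta)$ be an irreducible smooth representation of $\tU(V)$ such that $\phi$ has sign $(-1)^{b-1} \sgn(\tau)$. \textup{(}For the other sign, the lift is zero.\textup{)}
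\begin{itemize}[leftmargin=3.2em]
\item[$(\Theta)_\tau$] If $\Theta_{V,W}(\pi)$ is nonzero, then it has finite length and its maximal semisimple quotient $\theta_{V,W}(\pi)$ is irreducible. If moreover $\pi$ is tempered, then $\Theta_{V,W}(\pi) = \theta_{V,W}(\pi)$.

\item[$(\mathrm{P1})_\tau$] Suppose that $\dim W = \dim V$. Then $\Theta_{V,W}(\pi) \ne 0$ if and only if
\[ \epsilon(V) \cdot \epsilon(W) = \epsilon(\tfrac12, \phi \otimes \tau^\vee, \psi_2^E). \]
In this case $\theta_{V,W}(\pi) = \pi(\phi,\eta')$, where
\[ \eta'(\alpha)/\eta(\alpha) = \epsilon(\tfrac12, \alpha \otimes \tau^\vee, \psi_2^E). \]

\item[$(\mathrm{P2})_\tau$] Suppose that $\dim W = \dim V + a$. If $\phi$ does not contain $\tau$, then $\Theta_{V,W}(\pi) \ne 0$ for both choices of $W$. If $\phi$ contains $\tau$, then $\Theta_{V,W}(\pi) \ne 0$ if and only if $\epsilon(V) \cdot \epsilon(W) = \eta(\tau)$. When the lift is nonzero,
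\[ \theta_{V,W}(\pi) = \pi(\phi \oplus \tau, \eta') \quad \text{with} \quad \eta'|_{S_\phi} = \eta. \]
\end{itemize}
\end{thm}

Iterating $(\mathrm{P2})_\tau$, and using the usual theta correspondence for summands of dimension one, we obtain a construction of every member of every supercuspidal $L$-packet, together with its label.

\begin{cor}
Let $\phi = \tau_1 \oplus \dots \oplus \tau_l$, where the $\tau_i$ are distinct irreducible conjugate self-dual representations of $W_E$ of the same sign, and let $\eta \in \Irr(S_\phi)$.
Let $V_i$ be the Hermitian space of dimension $\dim \tau_1 + \dots + \dim \tau_i$ with $\epsilon(V_i) = \eta(\tau_1) \cdots \eta(\tau_i)$.
Then $\pi(\phi,\eta)$ is obtained from the zero space by the successive big lifts to $V_1, \dots, V_l$ attached to $\tau_1, \dots, \tau_l$.
\end{cor}

Some remarks on the theorem and on earlier work are in order:

\begin{itemize}
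\item For $a=1$, the corresponding statements are due to Harris--Kudla--Sweet \cite{hks} and Gan--Ichino \cite{gi0}, \cite{gi}, together with the Howe duality of Waldspurger \cite{w} and Gan--Takeda \cite{gt}. Atobe--Gan \cite{ag} went on to describe the theta lifts of tempered representations for dual pairs of arbitrary size.

\item For $a=2$, the kernel is simply the restriction of $\Omega$, and one obtains the local Hermitian version of Ikeda's Miyawaki lifting \cite{ikeda}, \cite{ak}. Atobe \cite{atobe} studied local Miyawaki liftings for symplectic and metaplectic groups, in a setting where the representation of $\GL_2$ is not supercuspidal.

\item The papers \cite{g}, \cite{j} concern automorphic forms and their global $A$-parameters. We know of no published determination of the local correspondences for general $\tau$.

\item There is no restriction on the residue characteristic or on the ramification of $E$, $\tau$ and $\pi$. On the other hand, we treat only unitary groups and irreducible $\tau$. For $b \ne 0,1$, we determine only the infinitesimal character of the lift (Proposition \ref{p:inf}).

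\item Like \cite{gi}, we take as input the local Langlands correspondence for unitary groups \cite{mok}, \cite{kmsw}, \cite{agikms}, and so inherit the dependence of these works on the twisted weighted fundamental lemma.
\end{itemize}

\subsection{Strategy of the proof}

There are three steps.

\begin{itemize}
\item We compute the Jacquet modules of $\K_{V,W}$, generalizing Kudla's filtration \cite{kudla}. Since no Schr\"odinger model is available, we use the method of deforming gradings due to Gomez--Gourevitch--Sahi \cite{ggs1}, \cite{ggs2}.

\item We deduce that the big lift of a tempered representation is a direct sum, possibly empty or infinite, of members of the expected $L$-packet. Here we adapt arguments from the classical theory: the comparison of reducibility points (cf.~\cite{ms}) and the analysis of exponents in \cite{gs}, \cite{gi0}.

\item A see-saw identity relates the cases $b=0$ and $b=1$ through Bessel and Fourier--Jacobi models. As in \cite{gi}, \cite{ag}, the Gross--Prasad conjecture then determines $\eta'$. The see-saw also shows that multiplicities are constant along the edges of a graph defined by root numbers. We connect each vertex of this graph to one with $n \le 1$, which proves nonvanishing and multiplicity one at the same time. This replaces the doubling method and the conservation relation.
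\end{itemize}

\subsection*{Notation}

We write $c$ for the conjugation of $E/F$, $\omega = \omega_{E/F}$ for the quadratic character, and $|\cdot|$ for the normalized absolute value of $E$.
Fix a nontrivial character $\psi$ of $F$ and a trace zero element $\delta \in E^\times$, and put $\psi^E_\lambda(x) = \psi(\frac{\lambda}{2} \Tr_{E/F}(\delta x))$ for $\lambda \in F^\times$.
All representations of $p$-adic groups are smooth.
We identify supercuspidal representations of $\GL_k(E)$ with irreducible representations of $W_E$, and write $\rho_s = \rho |\det|^s$ and $\rho[k] = \rho \boxtimes \mathrm{Sym}^{k-1}$.
A character of the center of $\GL_k(E)$ has \emph{exponent} $e$ if its absolute value is $|\det|^e$.
The representation $\tau$, of dimension $a \ge 2$, is fixed throughout.

\section{\textbf{Local Langlands correspondence}} \label{s:llc}

This section fixes our conventions and lists the known results that we use.

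\subsection{Hermitian spaces and double covers}

For a Hermitian space $V$ of dimension $n \ge 0$, put $\epsilon(V) = \omega((-1)^{n(n-1)/2} \det V)$.
For $\lambda \in F^\times$, let $\lambda V$ be $V$ with its form multiplied by $\lambda$, and let $L_\lambda$ be the line with form $\lambda \N_{E/F}$. Put
\[ \tU(V) = \{ (g,z) \in \U(V) \times E^\times/\N_{E/F}(E^\times) \mid \det g = z/z^c \}. \]
This is a double cover of $\U(V)$, and unipotent subgroups lift to it by $z=1$.
If $X \subset V$ is totally isotropic, we write $V = X \oplus V_0 \oplus X^*$ and lift $\GL(X)$ by $z = \det_X$.
Then the stabilizer $P(X)$ of $X$ has Levi component $\GL(X) \times \tU(V_0)$.
We write $J_X$ for the normalized Jacquet functor and $\rho \rtimes \pi_0$ for normalized induction.

\subsection{$L$-parameters}

A \emph{parameter} is a conjugate self-dual representation $\phi$ of $\WD_E$, together with a sign $\sgn(\phi)$ with which it is conjugate self-dual.
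An irreducible summand of $\phi$ is \emph{good} if it is conjugate self-dual with the same sign.
The group $S_\phi$ is the $\ZZ/2\ZZ$-vector space with basis the isomorphism classes of good summands, and $z_\phi \in S_\phi$ is their sum counted with multiplicity.

We normalize the correspondence for $\U(V)$ by the character $\psi^E_1$, as in \cite[\S 4.4]{gi}; it involves parameters of sign $(-1)^{n-1}$.
Every irreducible representation of $\tU(V)$ has the form $\pi(\phi,\eta) \otimes \mu(z)$ with $\mu$ a conjugate self-dual character, and we denote it by $\pi(\phi \otimes \mu, \eta)$.
This is well defined because the correspondence is compatible with twisting.
Parameters of both signs now occur, and the nontrivial element of the kernel of $\tU(V) \to \U(V)$ acts by $(-1)^{n-1} \sgn(\phi)$.
We use the following properties; see \cite[\S 2]{gi} and \cite{mok}, \cite{kmsw}, \cite{ka}.

\begin{itemize}
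\item $\pi(\phi,\eta)$ lives on the space $V$ with $\epsilon(V) = \eta(z_\phi)$. The central element $(z/z^c, z^n)$ acts on it by $\det \phi(z)$.

\item The correspondence respects temperedness, square-integrability and the Langlands classification. If $\phi$ is tempered and $\mu$ is a unitary character which is not conjugate self-dual, then
\begin{equation} \label{e:stab}
\mu \rtimes \pi(\phi,\eta) = \pi(\mu \oplus \phi \oplus (\mu^c)^{-1}, \eta).
\end{equation}

\item Replacing $V$ by $\lambda V$ multiplies $\eta(\alpha)$ by $\omega(\lambda)^{\dim \alpha}$. Passing to the contragredient replaces $\phi$ by $\phi^\vee$ and multiplies $\eta(\alpha)$ by $\omega(-1)^{(n-1)\dim \alpha}$.
\end{itemize}

We also need two results of M{\oe}glin \cite{m1}, \cite{m2}. For all pure inner forms, they can also be read off from the formula for Plancherel measures in \cite[\S A.7]{gi}.

\begin{itemize}
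\item Let $\inf(\phi)$ be the representation of $W_E$ obtained by replacing each $\rho[k]$ by $\rho_{(k-1)/2} \oplus \dots \oplus \rho_{(1-k)/2}$, and put $\inf(\pi(\phi,\eta)) = \inf(\phi)$. If $\rho$ is supercuspidal and $\pi$ is a subquotient of $\rho \rtimes \pi_0$, then $\inf(\pi) = \rho + \inf(\pi_0) + (\rho^c)^\vee$.

\item Let $\pi = \pi(\phi,\eta)$ be supercuspidal and $\rho$ unitary supercuspidal. If $\rho$ is not conjugate self-dual, then $\rho_x \rtimes \pi$ is irreducible for all real $x$. Otherwise it is reducible exactly for $x = \pm x(\rho,\pi)$, where $x(\rho,\pi) \in \frac12 \ZZ_{\ge 0}$ is an integer if and only if $\sgn(\rho) = \sgn(\phi)$. Moreover,
\begin{equation} \label{e:jord}
\phi = \bigoplus_\rho \bigl( \rho[2x(\rho,\pi)-1] \oplus \rho[2x(\rho,\pi)-3] \oplus \cdots \bigr),
\end{equation}
where terms $\rho[k]$ with $k \le 0$ are omitted.
\end{itemize}

\subsection{Root numbers}

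For parameters $\alpha$ and $\beta$ of opposite signs, put
\[ \langle \alpha, \beta \rangle = \epsilon(\tfrac12, \alpha \otimes \beta^\vee, \psi^E_2) \in \{\pm 1\}. \]
By \cite[\S 5]{ggp}, this is multiplicative in each variable, trivial on summands of the form $\rho \oplus (\rho^c)^\vee$, and satisfies
\begin{equation} \label{e:sym}
\langle \beta, \alpha \rangle = \epsilon(\tfrac12, \alpha \otimes \beta^\vee, \psi^E_{-2}) = \langle \alpha, \beta \rangle \cdot \omega(-1)^{\dim \alpha \dim \beta}.
\end{equation}

\begin{lem} \label{l:root}
Let $\rho$ and $\rho'$ be irreducible conjugate self-dual representations of $W_E$ such that $\rho[k]$ and $\rho'[l]$ have opposite signs.
If $\rho \cong \rho'$, then $\langle \rho[k], \rho'[l] \rangle = (-1)^{\min(k,l)}$.
Otherwise, it is the $kl$-th power of the sign $\epsilon(\frac12, \rho \otimes \rho'^\vee, \psi^E_2)$.
\end{lem}

\begin{proof}
Put $M = \rho \otimes \rho'^\vee$. By the Clebsch--Gordan rule, the root number is
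\[ \epsilon(\tfrac12, M, \psi^E_2)^{kl} \cdot \det(-\mathrm{Frob} \mid M^{I_E})^{kl - \min(k,l)}. \]
The eigenvalues of Frobenius on $M^{I_E}$ are stable under inversion. Hence the determinant is $-1$ if $M$ contains the trivial representation and $+1$ otherwise. If $\rho \cong \rho'$, then $kl$ is even.
\end{proof}

\section{\textbf{Bessel and Fourier--Jacobi models}}

In this section, we introduce generalized Whittaker functors and put the Gross--Prasad conjecture in a form which is uniform in the corank.

\subsection{Weil representations} \label{ss:weil}

Let $\WW$ be a skew-Hermitian space, regarded as a symplectic space over $F$ by taking the trace.
For a character $\chi$ of $E^\times$ extending $\omega$, let $\omega_{\psi,\chi,\WW}$ be the Weil representation of $\U(\WW)$.
The representation $\omega_\WW = \omega_{\psi,\chi,\WW} \otimes \chi(z)^{-1}$ of $\tU(\WW)$ is independent of $\chi$ and multiplicative in orthogonal sums.
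In a mixed model, the general linear group of an isotropic subspace acts \emph{geometrically}, i.e.~by substitution of variables, normalized to be unitary \cite{k}.

Let $M = \prod_i \tU(V_i) \times \prod_j \GL(X_j)$.
Each symplectic $M$-module that we meet is an orthogonal sum of modules of the following two kinds, and we let $M$ act on its Heisenberg representation accordingly.
\begin{itemize}
\item For $\WW = \Hom_E(V_i,V_j)$ with $i \ne j$, we pull back $\omega_\WW$ using $z = z_i^{-\dim V_j} z_j^{\dim V_i}$.
\item For a module with an $M$-stable Lagrangian, we use the geometric action.
\end{itemize}
The result does not depend on the decomposition.
Indeed, the standard intertwining integral shows that the geometric action is independent of the Lagrangian.
Also, an $M$-stable Lagrangian in a sum of copies of $\Hom_E(V_i,V_j)$ is an $E$-subspace, so the two rules agree there by the mixed model and the congruence $z/z^c \equiv z^2$ modulo norms.
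For the same reasons, this action is compatible with restriction from $\tU(V_i)$ to $\tU(V_i') \times \tU(V_i'')$ or to a Levi subgroup.

\subsection{Generalized Whittaker functors} \label{ss:gw}

Let $\bS_p$ be the $p$-dimensional irreducible module over $E$ for an $\mathfrak{sl}_2$-triple $(e,h,f)$.
We give it a Hermitian form for which $e,h,f$ are skew-adjoint, scaled as follows: $\langle v,v \rangle = 1$ for some $v$ of weight $0$ if $p$ is odd, and $\langle fv,v \rangle = \delta$ for some $v$ of weight $1$ if $p$ is even.

An orthogonal decomposition $\VV = \bigoplus_i V_i \otimes \bS_{p_i}$ defines a triple $\gamma = (e,h,f)$ in $\fg = \operatorname{Lie} \U(\VV)$, and all triples arise in this way.
The group $M = \prod_i \tU(V_i)$ maps to $\tU(\VV)$ by $z = \prod_i z_i^{p_i}$.
Grade $\fg$ by $h$ and put $U = \exp \fg_{\ge 1}$.
The form $\tr(f[y,y'])$ on $\fg_1$ is symplectic, so $U$ has a unique irreducible representation $\omega_\gamma$ on which $\exp y$ acts by $\psi(\tr(fy))$ for $y \in \fg_{\ge 2}$.
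For a representation $\Pi$ of $\tU(\VV)$, put
\[ \F_\gamma(\Pi) = (\Pi \otimes \omega_\gamma^\vee)_U. \]
By \S\ref{ss:weil}, this is an exact functor to representations of $M$.
When $\VV = V \otimes \bS_p \oplus W$, we denote it by $D_{p,V}$.
The following is proved in \S\ref{ss:stages}; it is an analog of a result of \cite{ggs1} for $\GL_n$.

\begin{prop} \label{p:stages}
Let $\VV = V \otimes \bS_p \oplus \VV'$, let $\gamma' = (e',h',f')$ be a triple on $\VV'$ with $f'^p = 0$, and let $\gamma$ be the resulting triple on $\VV$.
Then $\F_\gamma \cong \F_{\gamma'} \circ D_{p,V}$, equivariantly for $\tU(V)$ and for the group attached to $\gamma'$.
\end{prop}

\subsection{Gross--Prasad conjecture}

The functor $D_{p,L_\lambda}$ is the Bessel functor if $p$ is odd and the Fourier--Jacobi functor if $p$ is even.
In the latter case, $\fg_1$ consists of the maps $y_w(u) = \langle u,v \rangle w - \langle u,w \rangle v$ for $w \in W$, and one finds
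\[ \tr(f[y_w,y_{w'}]) = \Tr_{E/F}(\lambda \delta \langle w,w' \rangle). \]
Thus the Weil representation involved is $\omega_{\lambda \delta W}$.
For irreducible representations $\pi$ of $\tU(L_\lambda \otimes \bS_p \oplus W)$ and $\sigma$ of $\tU(W)$, put
\[ g_\lambda(\pi,\sigma) = \dim \Hom_{\tU(W)}(D_{p,L_\lambda} \pi, \sigma). \]
This is at most $1$ by \cite{agrs}, \cite{sun}, \cite[\S\S 15--16]{ggp}.
For a parameter $\phi'$, define a character of the component group of any parameter of the opposite sign by
\[ \eta_{\phi',\lambda}(\alpha) = \langle \alpha, \phi' \rangle \cdot \omega(\lambda)^{\dim \alpha}. \]

\begin{thm}[Beuzart-Plessis \cite{bp1}, \cite{bp2}, Gan--Ichino \cite{gi}] \label{t:gp}
Let $\phi$ and $\phi'$ be tempered parameters of opposite signs with $p = \dim \phi - \dim \phi' \ge 1$, and let $\lambda \in F^\times$. Then
\[ \pi = \pi(\phi, \eta_{\phi',\lambda}) \quad \text{and} \quad \sigma = \pi(\phi', \eta_{\phi,-\lambda}) \]
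live on spaces of the form $L_\lambda \otimes \bS_p \oplus W$ and $W$, and $g_\lambda(\pi,\sigma) = 1$. For every other pair in these Vogan $L$-packets living on such spaces, $g_\lambda = 0$.
\end{thm}

\begin{proof}
We only have to translate the recipe of \cite[\S 3.2]{gi}, applied to $\pi \otimes \sigma^\vee$. Put $n = \dim W$.
For $p=1$ and $\lambda = (-1)^n$, the recipe and \eqref{e:sym} give
\[ \eta_\pi(\alpha) = \langle \alpha,\phi' \rangle \, \omega(-1)^{n \dim \alpha}, \qquad \eta_{\sigma^\vee}(\beta^\vee) = \langle \beta,\phi \rangle. \]
For the Fourier--Jacobi model with $p=0$ and $\lambda = 1$, they give
\[ \eta_\pi(\alpha) = \langle \alpha,\phi' \rangle, \qquad \eta_{\sigma^\vee}(\beta^\vee) = \langle \beta,\phi \rangle \, \omega(-1)^{n \dim \beta}. \]
In both cases, the formula for the contragredient yields the stated characters. Rescaling the spaces gives all $\lambda$.
By \cite[Theorems 15.1 and 16.1]{ggp}, a general $p$ reduces to these cases upon replacing $\sigma$ by $\rho \rtimes \sigma$, with $\rho$ an auxiliary unitary supercuspidal representation which is not conjugate self-dual. This does not affect the characters. For odd $p$, it exchanges the roles of the two groups and replaces $\lambda$ by $-\lambda$, and the statement is invariant under this exchange.
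\end{proof}

\begin{cor} \label{c:signs}
Let $\phi$ be a tempered parameter of dimension $n \ge 1$, and let $\eta \in \Irr(S_\phi)$.
Then $\eta = \eta_{\phi',\lambda}$ for some $\lambda$ and some tempered $\phi'$ of dimension $n-1$. The same holds with $n$ in place of $n-1$.
\end{cor}

\begin{proof}
The restriction of $\pi(\phi,\eta)$ to the group of a nondegenerate hyperplane has an irreducible tempered quotient; see \cite[Lemma 12.5]{gs} and \cite[\S 5.5]{gi}. So the first assertion follows from Theorem \ref{t:gp}.
For the second, apply the first to $\phi \oplus \chi$ and an extension of $\eta$, where $\chi$ is a character of sign $\sgn(\phi)$.
\end{proof}

\section{\textbf{Endoscopic theta correspondences}} \label{s:kernel}

In this section, we define the kernels and state a weak form of the main theorem.

\subsection{The representations $\Omega$} \label{ss:omega}

Let $\VV$ be a Hermitian space of dimension $aN$. We define an irreducible representation $\Omega_\VV = \Omega^\tau_\VV$ of $\tU(\VV)$, whose parameter has sign $(-1)^{N-1} \sgn(\tau)$.

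The group $\tU(\VV)$ has exactly one representation with parameter $\tau[N]$.
Suppose that $\VV$ has no totally isotropic subspace of dimension $a$, i.e.~that $N \le 1$, or $N = 2$ and $\epsilon(\VV) = -1$.
Then this representation is supercuspidal, as its infinitesimal character shows, and we take it to be $\Omega_\VV$.

For all other $\VV$, it is not supercuspidal. This follows from \eqref{e:jord} if $N \ge 3$, and for $N=2$ it is the subrepresentation of $\tau_{1/2} \rtimes \Omega_0$.
We then write $\VV$ as the sum of a split space and a space $\VV'$ of the previous kind, of dimension $aN'$, and let $\Omega_\VV$ be the unique irreducible subrepresentation of
\begin{equation} \label{e:costd}
\tau_{-(N-1)/2} \times \tau_{-(N-3)/2} \times \dots \times \tau_{-(N'+1)/2} \rtimes \Omega_{\VV'}.
\end{equation}
Let $\zeta_j$ be the unique irreducible subrepresentation of $\tau_{-(j-1)/2} \times \dots \times \tau_{(j-1)/2}$.

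\begin{lem} \label{l:jomega}
Let $\VV = X \oplus \VV_0 \oplus X^*$. Then $J_X \Omega_\VV = 0$ unless $\dim X = aj$ for some $j$, in which case
\[ J_X \Omega_\VV \cong \zeta_j |\det|^{-(N-j)/2} \otimes \Omega_{\VV_0}. \]
\end{lem}

\begin{proof}
By \eqref{e:jord}, we have $x(\tau,\Omega_{\VV'}) = (N'+1)/2$. Thus any two neighbouring factors of \eqref{e:costd} induce reducibly, and $\Omega_\VV$ lies in each of the representations obtained by replacing two neighbours by their irreducible subrepresentation.
The cuspidal Jacquet module of \eqref{e:costd} is multiplicity-free. By the geometric lemma, the only term which occurs for all these subrepresentations is the inducing representation itself.
Hence the cuspidal Jacquet module of $\Omega_\VV$ is irreducible, and the lemma follows by transitivity.
\end{proof}

\subsection{The kernels}

Let $\dim V = n$ and $\dim W = n + ab$ with $b \in \ZZ$. The space
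\[ \VV = (-V) \otimes \bS_{a-1} \oplus W \]
has dimension $aN$ with $N = n+b$. We define
\[ \K_{V,W} = D_{a-1,-V}(\Omega_\VV) \otimes (\det \tau)(z_V)^{-1}, \]
where $z_V$ is the second coordinate on $\tU(V)$.

Put $\kappa = (-1)^{(a-1)N} \sgn(\tau)$. The kernels of the covers $\tU(W)$ and $\tU(V)$ act on $\K_{V,W}$ by $\kappa (-1)^{an}$ and $\kappa^{a-1} (-1)^{a \dim W} \sgn(\tau)^a$ respectively.
It follows that, on both sides, only parameters of sign $(-1)^{b-1} \sgn(\tau)$ occur.

To treat both directions together, let $(A,B)$ be either $(V,W)$ or $(W,V)$. We write $\K_{A,B}$ for the same module $\K_{V,W}$, and put
\[ b(A,B) = (\dim B - \dim A)/a, \qquad \Theta_{A,B}(\Sigma) = (\K_{A,B} \otimes \Sigma)_{\tU(A)}. \]
The functor $\Theta_{A,B}$ is right exact. For irreducible representations $\pi$ of $\tU(V)$ and $\pi'$ of $\tU(W)$, put
\[ m(\pi,\pi') = \dim (\K_{V,W} \otimes \pi \otimes \pi'^\vee)_{\tU(V) \times \tU(W)} \in \ZZ_{\ge 0} \cup \{\infty\}. \]
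This is nonzero if and only if $\pi'$ is a quotient of $\Theta_{V,W}(\pi)$, or equivalently $\pi^\vee$ is a quotient of $\Theta_{W,V}(\pi'^\vee)$.

\subsection{The correspondence of $L$-parameters}

The proof of the following theorem occupies \S\S\ref{s:weak}--\ref{s:kudla}.

\begin{thm} \label{t:weak}
Let $\phi$ be a tempered parameter.
\begin{enumerate}
\item If $b \in \{0,1\}$ and $\pi$ is a representation of $\tU(V)$ with parameter $\phi$, then $\Theta_{V,W}(\pi)$ is a direct sum of irreducible representations with parameter $\phi \oplus \tau[b]$.
\item If $b=0$ and $\pi'$ is a representation of $\tU(W)$ with parameter $\phi$, then $\Theta_{W,V}(\pi'^\vee)$ is a direct sum of irreducible representations with parameter $\phi^\vee$.
\end{enumerate}
\end{thm}

In both cases, the multiplicities are the numbers $m(\pi,\pi')$. The proof also gives (Corollary \ref{c:ind})
\begin{equation} \label{e:mstab}
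m(\mu \rtimes \pi, \mu \rtimes \pi') = m(\pi,\pi')
\end{equation}
for $b \in \{0,1\}$, tempered $\pi$, $\pi'$, and $\mu$ as in \eqref{e:stab}. We refer to the operation $\pi \mapsto \mu \rtimes \pi$ as \emph{stabilization}.

\section{\textbf{Proof of the main theorem in the tempered case}} \label{s:seesaw}

In this section, we deduce the tempered case of Theorem \ref{t:main} from Theorems \ref{t:gp} and \ref{t:weak}. All irreducible representations and parameters are tempered.

\subsection{See-saw}

Let $\dim V = \dim W$ and $V = V' \oplus L_\lambda$. Put $W' = L_{-\lambda} \otimes \bS_{a-1} \oplus W$, so that $\dim W' = \dim V' + a$.
The pairs $(V,W)$ and $(V',W')$ give the same space $\VV$, and Proposition \ref{p:stages} shows that
\[ \K_{V,W} \cong D_{a-1,L_{-\lambda}}(\K_{V',W'}) \]
as representations of $\tU(V') \times \tU(W)$.
Let $\sigma$ and $\pi'$ be irreducible representations of $\tU(V')$ and $\tU(W)$, with parameters $\phi'$ and $\phi$.
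Tensoring with $\sigma \otimes \pi'^\vee$ and taking coinvariants, we obtain from Theorem \ref{t:weak} the see-saw identity
\begin{equation} \label{e:seesaw}
\sum_{\pi} m(\pi,\pi') \, g_\lambda(\pi,\sigma) = \sum_{\sigma'} m(\sigma,\sigma') \, g_{-\lambda}(\sigma',\pi').
\end{equation}
Here $\pi$ runs over the representations of $\tU(V)$ with parameter $\phi$, and $\sigma'$ over those of $\tU(W')$ with parameter $\phi' \oplus \tau$.
On the left, we have used that $g_\lambda(\pi^\vee,\sigma^\vee) = g_\lambda(\pi,\sigma)$ in corank one, by unitarity.

\subsection{Characters of component groups}

\begin{prop} \label{p:eta}
\hfill
\begin{enumerate}
\item If $b=0$ and $m(\pi,\pi') \ne 0$, then $\eta_{\pi'}(\alpha) = \eta_\pi(\alpha) \langle \alpha,\tau \rangle$.
\item If $b=1$ and $m(\sigma,\sigma') \ne 0$, then $\eta_{\sigma'}$ extends $\eta_\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
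By Theorem \ref{t:gp}, a nonzero term on the left and a nonzero term on the right of \eqref{e:seesaw} must satisfy
\begin{equation} \label{e:four}
\eta_\pi = \eta_{\phi',\lambda}, \quad \eta_\sigma = \eta_{\phi,-\lambda} \qquad \text{and} \qquad \eta_{\sigma'} = \eta_{\phi,-\lambda}, \quad \eta_{\pi'} = \eta_{\phi' \oplus \tau,\lambda}.
\end{equation}
These equalities imply both conclusions. So it suffices to exhibit the given pair in a nonzero term of some instance of \eqref{e:seesaw}.

For (i), we may assume that $V \ne 0$. Corollary \ref{c:signs} provides $\lambda$ and $\sigma$ with $g_\lambda(\pi,\sigma) = 1$.

For (ii), use Corollary \ref{c:signs} to write $\eta_{\sigma'} = \eta_{\phi,-\lambda}$ with $\dim \phi \equiv \dim \phi' + 1 \bmod 2$.
After stabilizing $\phi$ or the pair $(\sigma,\sigma')$, we may assume that $\dim \phi = \dim \phi' + 1$.
Then Theorem \ref{t:gp} provides $\pi'$ with $g_{-\lambda}(\sigma',\pi') = 1$.
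\end{proof}

\subsection{Multiplicities}

From now on, $\phi$ has sign $-\sgn(\tau)$ and $\phi'$ has sign $\sgn(\tau)$. For $\eta \in \Irr(S_\phi)$ and $\eta' \in \Irr(S_{\phi' \oplus \tau})$, put
\[ m_0(\phi,\eta) = m\bigl(\pi(\phi,\eta), \pi(\phi, \eta \cdot \langle \cdot,\tau \rangle)\bigr), \qquad
m_1(\phi',\eta') = m\bigl(\pi(\phi',\eta'|_{S_{\phi'}}), \pi(\phi' \oplus \tau,\eta')\bigr). \]
By Theorem \ref{t:weak} and Proposition \ref{p:eta}, the tempered case of Theorem \ref{t:main} is the assertion that all these numbers equal $1$. (The conditions on $\epsilon(W)$ come from evaluating the characters at $z_\phi$ and $z_{\phi' \oplus \tau}$.)

\begin{lem} \label{l:link}
If $\dim \phi - \dim \phi'$ is odd, then $m_0(\phi,\eta_{\phi',\lambda}) = m_1(\phi',\eta_{\phi,-\lambda})$ for all $\lambda \in F^\times$.
\end{lem}

\begin{proof}
By stabilization, we may assume that $\dim \phi = \dim \phi' + 1$. By Theorem \ref{t:gp}, the four representations defined by \eqref{e:four} live on spaces as in \eqref{e:seesaw}, and each side of that identity reduces to one term.
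\end{proof}

\begin{lem} \label{l:base}
We have $m_0(0,1) = 1$, and $m_1(\phi',\eta') = 1$ if $\dim \phi' \le 1$.
\end{lem}

\begin{proof}
Since $\K_{0,W} = \Omega_W$, only the case of a character $\phi' = \chi$ needs an argument.
Choose $\lambda$ with $\eta'(\chi) = \omega(-\lambda)$, so that $V' = L_{-\lambda}$.
By Lemma \ref{l:root}, we have $\eta' = \eta_{\phi,-\lambda}$ with $\phi = 0$ or $\phi = \tau[2]$.
In the first case, Lemma \ref{l:link} applies.

In the second case, let $\sigma' = \pi(\chi \oplus \tau,\eta')$ live on $W'$, and apply Theorem \ref{t:gp} to $\tau[2]$, $\chi \oplus \tau$ and $\lambda$.
As $\eta_{\chi \oplus \tau,\lambda}(\tau[2]) = -1$, the space $\VV = L_\lambda \otimes \bS_{a-1} \oplus W'$ has $\epsilon(\VV) = -1$. So $\Omega_\VV$ is the representation with parameter $\tau[2]$, and $g_\lambda(\Omega_\VV,\sigma') = 1$.
This says that $\sum_\sigma m(\sigma,\sigma') = 1$, where $\sigma$ runs over the characters of the compact group $\tU(V')$.
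By Theorem \ref{t:weak}, only the character with parameter $\chi$ can contribute.
\end{proof}

We now want to lower the dimension using Corollary \ref{c:signs}. The difficulty is that the sign $\eta'(\tau)$ has to be matched as well. We do this with the parameter $\tau[2]$: by Lemma \ref{l:root}, an irreducible $\beta$ satisfies $\langle \beta,\tau[2] \rangle = -1$ if and only if $\beta \cong \tau$.

\begin{lem} \label{l:notau}
If $\phi'$ does not contain $\tau$, then $m_1(\phi',\eta') = 1$.
\end{lem}

\begin{proof}
For a parameter $\phi_1$, let $\phi_1^\uparrow$ be obtained by replacing each good summand $\tau[k]$ by $\tau[k+2]$.
This operation preserves component groups and the parity of dimensions. By Lemma \ref{l:root}, it satisfies $\langle \alpha^\uparrow,\beta^\uparrow \rangle = \langle \alpha,\beta \rangle$.

Our assumption means that $\phi' = \phi_1^\uparrow$ for some $\phi_1$. We argue by induction on $n = \dim \phi_1$.
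If $n \le 1$, then $\phi' = \phi_1$ since $a \ge 2$, and Lemma \ref{l:base} applies.

Let $n \ge 2$. By Corollary \ref{c:signs}, there are $\lambda$ and a parameter $\phi_2$ of dimension $n-1$ such that $\eta'$ agrees with $\eta_{\phi_2^\uparrow,-\lambda}$ on $S_{\phi'}$.
Hence $\eta' = \eta_{\phi,-\lambda}$ on all of $S_{\phi' \oplus \tau}$ for one of the two parameters
\[ \phi = \phi_2^\uparrow \quad \text{or} \quad \phi = \phi_2^\uparrow \oplus \tau[2]. \]
By Corollary \ref{c:signs} again, there are $\nu \in F^\times$ and a parameter $\phi_3$ of dimension $n-2$ such that $\eta_{\phi',\lambda}$ and $\eta_{\phi_3^\uparrow,\nu}$ agree on $S_{\phi_2^\uparrow}$.
Both are trivial on $\tau[2]$, because neither $\phi'$ nor $\phi_3^\uparrow$ contains $\tau$. So they agree on $S_\phi$, and Lemma \ref{l:link} gives
\[ m_1(\phi',\eta') = m_0(\phi,\eta_{\phi',\lambda}) = m_0(\phi,\eta_{\phi_3^\uparrow,\nu}) = m_1(\phi_3^\uparrow,\eta_{\phi,-\nu}). \]
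The last term is $1$ by induction.
\end{proof}

\subsection{Completion of the proof}

We show that $m_0$ and $m_1$ are identically $1$ by induction on the dimension $n$ of the parameter. The case $n=0$ is in Lemma \ref{l:base}.
For $n \ge 1$, Corollary \ref{c:signs} and Lemma \ref{l:link} identify $m_0(\phi,\eta)$ with a value of $m_1$ in dimension $n-1$.
If $\phi'$ contains $\tau$, then $S_{\phi' \oplus \tau} = S_{\phi'}$, and in the same way $m_1(\phi',\eta')$ is a value of $m_0$ in dimension $n-1$.
The remaining case is Lemma \ref{l:notau}.

\section{\textbf{Proof of Theorem \ref{t:weak}}} \label{s:weak}

\subsection{Kudla's filtration}

In this section, $b$ is arbitrary. We shall derive Theorem \ref{t:weak} from the following theorem, which is proved in the next two sections.

\begin{thm} \label{t:kudla}
Let $A = X \oplus A_0 \oplus X^*$ with $\dim X = k \ge 1$, and put $e(l) = \frac12 (b(A,B) + l/a)$.
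There is a filtration $J^0 \subset \dots \subset J^k = J_X \K_{A,B}$ by representations of $\GL(X) \times \tU(A_0) \times \tU(B)$ such that:
\begin{enumerate}
\item If $B = Y \oplus B_0 \oplus Y^*$ with $\dim Y = k$, then
\[ J^0 \cong \Ind_{P(Y)}^{\tU(B)} \bigl( C_c^\infty(\Isom_E(X,Y)) \otimes \K_{A_0,B_0} \bigr), \]
where $\GL(X) \times \GL(Y)$ acts by translation. If there is no such $Y$, then $J^0 = 0$.

\item For $l \ge 1$, the quotient $J^l/J^{l-1}$ is zero unless $a \mid l$. As a representation of $\GL(X)$, it is parabolically induced from the stabilizer of a subspace $X_0$ of dimension $l$, and the center of $\GL(X_0)$ acts on the inducing representation by a character of exponent $e(l)$.

\item If $a \mid k$, then $J^k/J^{k-1} \cong T_k |\det|^{e(k)} \otimes \K_{A_0,B}$. Here $T_k$ is a representation of $\GL_k(E)$ with unitary central character, which depends only on $k$ and on whether $A$ is $V$ or $W$. For $A = W$, it is $\zeta_{k/a}$.
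\end{enumerate}
\end{thm}

We write $T_k^V$ and $T_k^W$ in the two cases, and set them equal to zero if $a \nmid k$. Terms involving a space $A_0$ or $B_0$ which does not exist are understood to be zero.

\begin{cor} \label{c:ind}
Let $\rho$ be an irreducible tempered representation of $\GL_k(E)$, and let $s > -\frac12(b(A,B)+1)$ be real. For every representation $\Sigma$ of $\tU(A_0)$,
\[ \Theta_{A,B}(\rho_s \rtimes \Sigma) \cong \rho_s \rtimes \Theta_{A_0,B_0}(\Sigma). \]
\end{cor}

\begin{proof}
By Frobenius reciprocity, the left-hand side is $(J_X \K_{A,B} \otimes \rho_s \otimes \Sigma)_{\GL(X) \times \tU(A_0)}$. The piece $J^0$ contributes the right-hand side.
By Casselman's criterion, the center of $\GL(X_0)$ has exponents $\ge s$ on the Jacquet module of $\rho_s$.
Since $s + e(l) > 0$ for $l \ge a$, the $\GL(X)$-homology of $(J^l/J^{l-1}) \otimes \rho_s$ vanishes in all degrees.
\end{proof}

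Let a superscript ``$\cusp$'' denote the direct summand on which the general linear factor acts supercuspidally.
On this summand, only the two extreme pieces of the filtration survive.
Apply Theorem \ref{t:kudla} to a subspace $Y \subset B$ of dimension $k$, and put $T = (T_k^B)^{\cusp} |\det|^{(k/a - b(A,B))/2}$.
For any representation $\Sigma$ of $\tU(A)$, we obtain an exact sequence
\begin{equation} \label{e:cusp}
\Theta_{A_0,B_0}(J_X^{\cusp} \Sigma) \longrightarrow J_Y^{\cusp} \Theta_{A,B}(\Sigma) \longrightarrow T \otimes \Theta_{A,B_0}(\Sigma) \longrightarrow 0,
\end{equation}
in which $\GL(X)$ is identified with $\GL(Y)$. The kernel of the first map is a quotient of $T \otimes H_1(\tU(A), \K_{A,B_0} \otimes \Sigma)$.

\subsection{Reducibility points}

\begin{lem} \label{l:red}
Let $\pi$ and $\pi'$ be irreducible, with $\pi'$ a quotient of $\Theta_{A_0,B_0}(\pi)$.
Let $\rho$ be a conjugate self-dual supercuspidal representation of $\GL_k(E)$ and $x \ne 0$ a real number. Suppose that $J_X^{\cusp} \Sigma \cong \rho_x \otimes \pi$ for some $\Sigma$, and that neither $\rho_x$ nor $\rho_{-x}$ occurs in $T$.
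Then $\rho_x \rtimes \pi'$ is reducible.
\end{lem}

\begin{proof}
By \eqref{e:cusp}, the module $J_Y \Theta_{A,B}(\Sigma)$ has $\rho_x \otimes \Theta_{A_0,B_0}(\pi)$ as a direct summand, and $\rho_{-x}$ does not occur in it.
So there is a nonzero map $\Theta_{A,B}(\Sigma) \to \rho_x \rtimes \pi'$. It is not surjective, since $\rho_{-x} \otimes \pi'$ occurs in $J_Y(\rho_x \rtimes \pi')$.
\end{proof}

\begin{lem} \label{l:T}
We have $(T_k^V)^{\cusp} = (T_k^W)^{\cusp} = 0$ unless $k = a$. Moreover, $T_a^W = \tau$, and $(T_a^V)^{\cusp}$ is a multiple of $\tau^\vee$.
\end{lem}

\begin{proof}
The assertions on $T_k^W$ are clear. Let $\rho^\vee$ be a supercuspidal subquotient of $T_k^V$. It is unitary, and it is a quotient because $T_k^V$ has a central character.

Take $V = X \oplus X^*$ and $W = 0$. Then $J_X \K_{V,0} = T_k^V |\det|^{-k/2a}$.
Writing $1$ for the relevant character of $\tU(0)$, we obtain a nonzero map $\K_{V,0} \to \rho^\vee_{-k/2a} \rtimes 1$. It is not surjective, as $J_X \K_{V,0}$ has no positive exponent.
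By \eqref{e:jord}, this reducibility forces $k=a$ and $\rho$ conjugate self-dual. The image is then $\Omega_V^{\rho^\vee} = (\Omega_V^\rho)^\vee$, so that $\Theta_{V,0}(\Omega_V^\rho) \ne 0$.

Suppose that $\rho \not\cong \tau$. Apply Lemma \ref{l:red} with $\pi = \Omega_V^\rho$, $x = -\frac32$, and $\Sigma$ the representation $\Omega^\rho$ of the split space of dimension $4a$.
It shows that $\rho_{-3/2} \rtimes 1$ is reducible, contradicting \eqref{e:jord}.
\end{proof}

For $b < 0$, put $\inf(\tau[b]) = -\inf(\tau[-b])$. Then for all $b \in \ZZ$,
\begin{equation} \label{e:infb}
\inf(\tau[b]) = \inf(\tau[b-2]) + \tau_{(b-1)/2} + \tau_{(1-b)/2}.
\end{equation}

\begin{prop} \label{p:inf}
For any $b \in \ZZ$, if $m(\pi,\pi') \ne 0$, then $\inf(\pi') = \inf(\pi) + \inf(\tau[b])$.
\end{prop}

\begin{proof}
We use induction on $\dim V + \dim W$.
Suppose that $\pi' \subset \rho \rtimes \pi_0'$ with $\rho$ supercuspidal, so that $J_Y^{\cusp} \Theta_{V,W}(\pi)$ maps onto $\rho \otimes \pi_0'$.
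By \eqref{e:cusp}, one of the following holds:
\begin{itemize}
\item $m(\pi_0,\pi_0') \ne 0$ for some irreducible subquotient $\rho \otimes \pi_0$ of $J_X \pi$;
\item $\rho = \tau_{(1-b)/2}$ and $m(\pi,\pi_0') \ne 0$.
\end{itemize}
In either case, the assertion follows by induction and \eqref{e:infb}.
By Lemma \ref{l:T}, the same argument applies to $\Theta_{W,V}(\pi'^\vee) \to \pi^\vee$ if $\pi$ is not supercuspidal.

Now let $\pi$ and $\pi'$ be supercuspidal. For a conjugate self-dual $\rho$, put $x = x(\rho,\pi)$ and $x' = x(\rho,\pi')$. We have $x \equiv x' \bmod \ZZ$, since the two parameters have the same sign.
If $x > 0$, the irreducible subrepresentation of $\rho_x \rtimes \pi$ has Jacquet module $\rho_x \otimes \pi$. So Lemma \ref{l:red}, applied in both directions, gives:
\begin{itemize}
\item if $x > 0$, then $x' = x$, unless $\rho = \tau$ and $x = \frac12|b-1|$;
\item if $x' > 0$, then $x = x'$, unless $\rho = \tau$ and $x' = \frac12|b+1|$.
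\end{itemize}
Thus $x = x'$ for all $\rho \ne \tau$. For $\rho = \tau$, a comparison of dimensions in \eqref{e:jord} then gives $x'^2 - x^2 = b$.
If $b = 0$, the two parameters are equal.
If $b > 0$, then $x' > x$, so that $x' = \frac12(b+1)$ and $x = \frac12(b-1)$. Thus the parameter of $\pi'$ is that of $\pi$ plus $\tau[b]$.
The case $b < 0$ is symmetric.
\end{proof}

\subsection{Completion of the proof}

A tempered parameter of given sign is determined by its infinitesimal character.
By Proposition \ref{p:inf}, it therefore suffices to show that $\Sigma = \Theta_{A,B}(\pi)$ is a direct sum of irreducible tempered representations if $\pi$ is tempered and $b(A,B) \in \{0,1\}$.
By Corollary \ref{c:ind} with $s=0$, we may assume that $\pi$ is square-integrable.
For such $\pi$, we treat all $b' = b(A,B) \le 1$. Put $\tau' = \tau$ if $B = W$ and $\tau' = \tau^\vee$ if $B = V$.

Consider the part of a Jacquet module of $\Sigma$ on which all general linear factors act supercuspidally.
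By iterating \eqref{e:cusp}, we see that it has a finite filtration whose graded pieces are isotypic for these factors, say of type $\rho_1 \otimes \dots \otimes \rho_l$. Here $(\rho_1,\dots,\rho_l)$ is a shuffle of a sequence occurring in a Jacquet module of $\pi$ and an initial segment of
\[ \tau'_{(1-b')/2}, \quad \tau'_{(3-b')/2}, \quad \tau'_{(5-b')/2}, \quad \dots. \]
In particular, the subquotients of $\Sigma$ have only finitely many supercuspidal supports in each Bernstein component. Hence finitely generated subrepresentations of $\Sigma$ have finite length \cite{bernstein}.

If $b' \le 0$, every nonempty shuffle as above has positive total exponent.
By Casselman's criterion, all irreducible subquotients of $\Sigma$ are then square-integrable.
Square-integrable constituents split off from any tempered representation of finite length \cite[Corollaire III.7.2]{w0}, so $\Sigma$ is semisimple.

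If $b' = 1$, the total exponent is again positive, except for the one-term sequence $(\tau')$ coming from the last term of \eqref{e:cusp}, for which it is zero.
The last map of \eqref{e:cusp} corresponds to a map
\[ \Sigma \longrightarrow (T_a^B)^{\cusp} \rtimes \Theta_{A,B_0}(\pi). \]
Its target is semisimple and tempered, by the case $b' = -1$. The sequence $(\tau')$ does not occur for its kernel, so the subquotients of the kernel are square-integrable.
As before, it follows that $\Sigma$ is semisimple and tempered. This proves Theorem \ref{t:weak}, and \eqref{e:mstab} follows from Corollary \ref{c:ind}.

\section{\textbf{Preparations for the proof of Theorem \ref{t:kudla}}}

In this section, $\Pi$ is a representation of $\tU(\VV)$ and $\fg = \operatorname{Lie} \U(\VV)$.
Lemmas \ref{l:deform} and \ref{l:vanish} are variants of results in \cite{ggs1}, \cite{ggs2}. We include proofs because we have to keep track of the action of stabilizers.

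\subsection{Degenerate Whittaker functors} \label{ss:deg}

A \emph{grading} is an element $S \in \fg$ which is diagonalizable on $\VV$ with rational eigenvalues. Let $\fg_j = \fg_j(S)$ be the weight spaces.
For $x \in \fg_{\ge -2}$, we call its component $\bar{x}$ of weight $-2$ the \emph{leading term}, and we put $\psi_x(\exp y) = \psi(\tr(xy))$.
We equip $\fg_1$ with the alternating form $\tr(\bar{x}[y,y'])$, whose radical is $\fg_1 \cap \fg^{\bar{x}}$.

For a subspace $\fa \subset \fg_1$, put $U_\fa = \exp(\fa \oplus \fg_{>1})$.
This group has a unique irreducible representation $\omega_\fa$ on which $\exp((\fa \cap \fa^\perp) \oplus \fg_{>1})$ acts by $\psi_x$. Put
\[ \F_{S,x,\fa} = (\Pi \otimes \omega_\fa^\vee)_{U_\fa} \otimes \Delta_{\fa \oplus \fg_{>1}}^{-1/2}, \qquad \F_{S,x} = \F_{S,x,\fg_1}. \]
A group $M$ as in \S\ref{ss:weil} which preserves the data acts on these spaces, and $\Delta_{\mathfrak{u}}$ denotes the modulus of its action on $\mathfrak{u}$.
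Note that $\F_{S,x}$ depends on the weight $-1$ component of $x$ only through its restriction to the radical of $\fg_1$.
We use two consequences of the Stone--von Neumann theorem.

\begin{itemize}
\item[(a)] If $\fa^\perp \subset \fa$, then $\F_{S,x,\fa} \cong \F_{S,x}$. Indeed, $\omega_{\fg_1}$ is compactly induced from $\omega_\fa$, with $M$ acting geometrically in the new variables. Integration over $\fg_1/\fa$ identifies the coinvariants up to the factor $\Delta_{\fg_1/\fa}^{1/2}$.

\item[(b)] If $\fc \subset \fa^\perp$ and $\fa \cap \fc = 0$, then $U_\fc$ acts on $\F_{S,x,\fa}$, and $\F_{S,x,\fa \oplus \fc} \cong (\F_{S,x,\fa} \otimes \omega_\fc^\vee)_{U_\fc} \otimes \Delta_\fc^{-1/2}$.
\end{itemize}

\subsection{Deformation of gradings}

Let $Z$ be a grading commuting with $S$, and put $S_t = S + tZ$. Let $\fa^+$ and $\fa^-$ be the parts of $\fg_1(S_t)$ of $Z$-weight $\ge 0$ and $\le 0$.
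For small $\varepsilon > 0$, we have $\fg_{\ge 1}(S_{t \pm \varepsilon}) = \fa^\pm \oplus \fg_{>1}(S_t)$. Hence
\begin{equation} \label{e:side}
\F_{S_{t \pm \varepsilon},x} = \F_{S_t,x,\fa^\pm}
\end{equation}
whenever both sides are defined.

\begin{lem} \label{l:deform}
Suppose that the leading term $f$ of $x$ for $S_t$ commutes with $Z$, and that $\fg^f \cap \fg_1(S_t)$ has no negative $Z$-weight. Let $\fr_t$ be its part of positive $Z$-weight.
Then $\F_{S_{t+\varepsilon},x} \cong \F_{S_t,x}$. Moreover, the vector group $\fr_t$ acts on $\F_{S_{t-\varepsilon},x}$, and for $\xi \in \fg_{-1}(S_t)$ of negative $Z$-weights,
\[ (\F_{S_{t-\varepsilon},x})_{\fr_t,\psi_{x+\xi}} \cong \F_{S_t,x+\xi} \otimes \Delta_{\fr_t}^{1/2}. \]
\end{lem}

\begin{proof}
The form on $\fg_1(S_t)$ pairs opposite $Z$-weights. So $\fa^+$ and $\fa^- \oplus \fr_t$ contain their orthogonal complements, and we apply (a) and (b).
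\end{proof}

Thus, as $t$ increases, the module changes only when a part of $\fg^f$ \emph{enters} $\fg_{\ge 1}(S_t)$, and it is then replaced by its coinvariants.

Suppose that $S = h$ belongs to a triple $\gamma$ commuting with $Z$. Then $Z$ defines a parabolic subgroup of the centralizer of $\gamma$, and its unipotent radical acts on $\F_\gamma(\Pi)$.
By the mixed model, it acts on $\F_{S_\varepsilon,f}$ through $\Pi$ alone. Since it has positive weights for all $t>0$, it commutes with all the later isomorphisms.
So when parts of this radical enter, the coinvariants are those for its original action on $\F_\gamma(\Pi)$.

\subsection{Proof of Proposition \ref{p:stages}} \label{ss:stages}

Let $(e_p,h_p,f_p)$ be the triple on $V \otimes \bS_p$, and let $\fg' = \operatorname{Lie} \U(\VV')$, graded by $h'$.
Take $S_t = h_p + th'$ and $x = f_p + f'$. For $0 \le t < 1$, the leading term is $f_p$.
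The $h'$-weights on $\VV'$ are at most $p-1$, so for $0 \le t \le 1$ the elements of $\fg^{f_p}$ in the trace-orthogonal complement $\fg''$ of $\fg'$ have weights $\le 0$.
Thus only the spaces $\fg'_j$ with $j \ge 2$ enter before $t = 1$, and Lemma \ref{l:deform} gives
\[ \F_{S_1,x,\fa^-} \cong (D_{p,V} \Pi)_{\exp \fg'_{\ge 2}, \psi_{f'}}. \]

At $t=1$, we have an orthogonal decomposition $\fg_1 = \fg_1' \oplus \fg_1''$, and $\fa^- \subset \fg_1''$.
On $\fg_1''$, the form given by $f_p$ is nondegenerate and pairs the $h'$-weights $i$ and $-i$, while the form given by $f'$ pairs $i$ and $2-i$.
By considering the component of highest $h'$-weight, we see that an element of $\fg_1''$ orthogonal to $\fa^-$ has only negative weights.
So $\fa^- \oplus \fg_1'$ contains its orthogonal complement, and the proposition follows from (a) and (b).

\subsection{Representations of bounded height}

We say that $\Pi$ has \emph{height} $\le d$ if $D_{p,L}\Pi = 0$ for all $p > d$ and all lines $L$.

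\begin{lem} \label{l:vanish}
If $\Pi$ has height $\le d$ and $\bar{x}^d \ne 0$, then $\F_{S,x,\fa} = 0$ for every $\fa$.
\end{lem}

\begin{proof}
Suppose not. Then $\Pi_{\exp \fg_{>1},\psi_x} \ne 0$, and this space has nonzero twisted coinvariants under the radical of $\fg_1$. So, after changing $x$ in weight $-1$, we have $\F_{S,x} \ne 0$.

Put $f = \bar{x}$, and choose a triple $\gamma = (e,h,f)$ commuting with $Z = S - h$.
Since $\fg_j = [f,\fg_{j+2}] \oplus \fg^e_j$, conjugation by $\exp \fg_{>0}$ allows us to assume that $x - f \in \fg^e$.
The $h$-weights of $\fg^e$ are $\ge 0$, so $x$ has leading term $f$ for $h + tZ$ for all $t \in [0,1]$.
The $h$-weights of $\fg^f$ are $\le 0$, so Lemma \ref{l:deform} applies throughout, and $\F_{S,x}$ is a quotient of $\F_\gamma(\Pi)$.
By Proposition \ref{p:stages}, $\F_\gamma$ factors through some $D_{p,L}$, where $p > d$ is the size of the largest Jordan block of $f$. This is a contradiction.
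\end{proof}

Let $\gamma = (e,h,f)$ commute with $S-h$ and $Z$. Write $\VV = \bigoplus_i V_i \otimes \bS_{p_i}$, where $S-h$ and $Z$ are scalar on each summand, and the $V_i$ are nondegenerate or occur in dual isotropic pairs.
The space $\Hom(\bS_p,\bS_q)^f$ is a sum of lines of $h$-weights $-|p-q|-2i$, for $0 \le i < \min(p,q)$.
This decomposes $\fg^f$, and dually $\fg^e$, into \emph{components} of type $(p,q,i)$.
We call such a component \emph{long} if $\max(p,q) + i \ge d$.

\begin{lem} \label{l:long}
Let $\Pi$ have height $\le d$, and let $f^d = 0$. Assume that:
\begin{itemize}
\item the eigenvalues of $S$ on $\VV$ are integers, and those of $Z$ lie in $\{0,\pm 1\}$;
\item the part of $\fg$ of $Z$-weight $2$ has even $S$-weights;
\item the part of $\fg^f$ of negative $Z$-weight has $S$-weights $\le 0$.
\end{itemize}
Let $t \ge 0$, and let $\xi \in \fg^e \cap \fg_{-1}(S_t)$ have negative $Z$-weights and a nonzero long component. Then $\F_{S_t,f+\xi} = 0$.
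Consequently, the long components of $\fr_t$ act trivially on $\F_{S_{t-\varepsilon},f}$.
\end{lem}

\begin{proof}
We first show that $\ell(\xi) = \sum_{j=0}^{d-1} f^{d-1-j} \xi f^j$ is nonzero.
Different components of $\xi$ contribute to different matrix blocks or different $h$-weights. So it suffices to treat a map $\xi : \bS_p \to \bS_q$ of type $(p,q,i)$ commuting with $e$.
Take bases $u_j = e^j u_0$ and $v_j = e^j v_0$ starting from lowest weight vectors. Up to a scalar, $\xi u_j = v_{j+s}$ with $s = \max(p,q) + i - p$.
The matrices of $f$ and $\xi$ have nonnegative integer entries, so no cancellation occurs in $\ell(\xi)$.
The term $f^{d-p} \xi f^{p-1}$ sends $u_{p-1}$ to a positive multiple of $f^{d-p} v_s$, which is nonzero because $s \ge d-p$.

Now suppose that $\F_{S_t,f+\xi} \ne 0$. Components of $Z$-weight $1$ enter at integral times, and those of $Z$-weight $2$ at times in $\frac12 + \ZZ$. So $\xi$ is homogeneous for $Z$.
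Increase the time until $\xi$ reaches weight $-2$.
If $\xi$ has $Z$-weight $-2$, nothing enters in between.
If it has $Z$-weight $-1$, something may enter at $t + \frac12$, and we add a term $\xi'$ of $Z$-weight $-2$ chosen so that the module stays nonzero.
At the final time, the leading term is $f + \xi$ or $f + \xi + \xi'$.
Its $d$-th power is nonzero, since its part of the same $Z$-weight as $\xi$ is $\ell(\xi)$.
By \eqref{e:side}, this contradicts Lemma \ref{l:vanish}.
\end{proof}

\subsection{Descent of $\Omega$}

The next proposition is a local counterpart of the descents of residual representations in \cite{grs}, \cite{gjs}.

\begin{prop} \label{p:descent}
The representation $\Omega_\VV$ has height $\le a$. If $\VV = V \otimes \bS_a \oplus W$, then
\[ D_{a,V}(\Omega_\VV) \cong (\det \tau)(z_V) \otimes \Omega_W. \]
\end{prop}

\begin{proof}
\emph{Step 1.} The heights of all $\Omega_\VV$ are at most $4a$.
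Indeed, by \cite{mw} and \cite{varma}, generalized Whittaker modules vanish outside the closure of the orbits occurring in the local character expansion, and maximal orbits have positive coefficients there.
The orbits for $\zeta_j$ satisfy $y^a = 0$ by \cite[II.2]{mw}.
As $\Omega_\VV$ is a subquotient of some $\zeta_j |\det|^s \rtimes \Omega_{\VV'}$ with $\dim \VV' \le 2a$, its orbits satisfy $y^{4a} = 0$ by \cite[II.1.3]{mw}.

\emph{Step 2.} Let $d \ge a$ be minimal such that all $\Omega_\VV$ have height $\le d$.
Let $\VV = L \otimes \bS_d \oplus W$ with $L$ a line, and $W = X \oplus W_0 \oplus X^*$.
Deform $h$ in the direction $Z$ which is $1$ on $X$, $-1$ on $X^*$ and $0$ elsewhere.
The unipotent radical of $P(X) \subset \tU(W)$ enters at $t = \frac12$ and $t=1$. The only other component to enter is $\Hom(L,X)$, which is long.
For $t \gg 0$, the functor is the Jacquet functor of $\tU(\VV)$ followed by $D_{d,L}$. Hence
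\begin{equation} \label{e:tower}
J_X D_{d,L} \Omega_\VV \cong |\det\nolimits_X|^{1/2} \otimes D_{d,L} J_X \Omega_\VV.
\end{equation}

\emph{Step 3.} We claim that if a supercuspidal $\sigma$ occurs in $D_{d,L} \Omega_\VV$ and $\dim \VV = aN$, then $d = a$ and $\sigma$ has parameter $\tau[N-1]$.
Let $\VV^+ = X \oplus \VV \oplus X^*$ with $\dim X = a$. By \eqref{e:tower} and Lemma \ref{l:jomega},
\[ J_X D_{d,L} \Omega_{\VV^+} \cong \tau_{-N/2} \otimes D_{d,L} \Omega_\VV. \]
So there is a map $D_{d,L} \Omega_{\VV^+} \to \tau_{-N/2} \rtimes \sigma$ which is neither zero nor surjective, and $x(\tau,\sigma) = N/2$.
By \eqref{e:jord}, the parameter of $\sigma$ contains $\tau[N-1]$. Its dimension is $aN - d$, which proves the claim.

If $d > a$, choose $\VV$ of minimal dimension with $D_{d,L} \Omega_\VV \ne 0$ for some $L$. This module is supercuspidal by \eqref{e:tower}, contradicting the claim. Thus $d = a$.

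\emph{Step 4.} We have $D_{a,L} \Omega_\VV \ne 0$ whenever $\VV = L \otimes \bS_a \oplus W$.
If $\Omega_\VV$ is supercuspidal, this is Theorem \ref{t:gp} for the parameters $(\tau,0)$ or $(\tau[2],\tau)$; note that $\langle \tau[2],\tau \rangle = -1$.
Otherwise $\VV = H \otimes \bS_a \oplus \VV_0$, where $H = L \oplus (-L)$ is a hyperbolic plane.
Deforming along an isotropic line of $H$, we see that $D_{a,H} \Omega_\VV$ surjects onto the Whittaker coinvariants of $\tau_{-(N-1)/2} \otimes \Omega_{\VV_0}$ for $\GL_a(E)$, which are nonzero.
But $D_{a,H} = D_{a,-L} \circ D_{a,L}$.

\emph{Step 5.} We show by induction on $N$ that $D_{a,L} \Omega_\VV \cong \Omega_W$ as a representation of $\tU(W)$.
If $W$ has no totally isotropic subspace of dimension $a$, then $D_{a,L} \Omega_\VV$ is supercuspidal by \eqref{e:tower}. By Steps 3 and 4 it is a nonzero multiple of $\Omega_W$, and the multiplicity is $1$ because $g_\lambda \le 1$.

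Otherwise, $D_{a,L} \Omega_\VV$ has no supercuspidal constituent, by Step 3 and \S\ref{ss:omega}.
By \eqref{e:tower} and induction, $J_X^{\cusp} D_{a,L} \Omega_\VV$ is zero for $\dim X \ne a$, and is the irreducible module $\tau_{-(N-2)/2} \otimes \Omega_{W_0}$ for $\dim X = a$.
So $D_{a,L} \Omega_\VV$ is irreducible and embeds in $\tau_{-(N-2)/2} \rtimes \Omega_{W_0}$. It is therefore $\Omega_W$.

Comparing central characters, we find that $\tU(L)$ acts by $(\det \tau)^N / (\det \tau)^{N-1}$.
For general $V$, Proposition \ref{p:stages} now shows that $D_{a,V} \Omega_\VV \cong \Omega_W$. By Schur's lemma, $\tU(V)$ acts by a character, and this is determined by its restriction to a diagonal torus.
\end{proof}

\section{\textbf{Proof of Theorem \ref{t:kudla}}} \label{s:kudla}

Absorbing the sign of the form on $V$, we write
\[ \VV = A \otimes \bS_p \oplus B \otimes \bS_q, \qquad \{p,q\} = \{a-1,1\}. \]
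Let $n_A$, $n_B$, $n_0$ be the dimensions of $A$, $B$, $A_0$.
We apply the previous section with $\Pi = \Omega_\VV$ and $d = a$. The unitary twist by $(\det \tau)(z_V)^{-1}$ is omitted until it matters.

\subsection{The Jacquet module as a sheaf}

Let $Z$ be $1$ on $X \otimes \bS_p$, $-1$ on $X^* \otimes \bS_p$ and $0$ elsewhere, and put $S_t = h + tZ$.
The components of $\fg^f$ of positive $Z$-weight are as follows, where $0 \le i < p$.
\[
\begin{array}{l|c|c|c}
\text{component} & \text{type} & \text{time of entry} & \text{modulus on } \GL(X) \\ \hline
\fp_i \cong \Herm(X^*,X) & (p,p,i) & i + \frac12 & |\det|^{k} \\
\fq_i \cong \Hom(A_0,X) & (p,p,i) & 2i+1 & |\det|^{n_0} \\
\fc \cong \Hom(B,X) & (q,p,0) & a-1 & |\det|^{n_B}
\end{array}
\]
Here $\fp_0 \oplus \fq_0$ is the Lie algebra of the unipotent radical of $P(X) \subset \tU(A)$.
The $\fp_i$ and $\fq_i$ with $i \ge 1$ occur only if $p = a-1$, so they are long.

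By Lemmas \ref{l:deform} and \ref{l:long}, the module $J = J_X \K_{A,B}$ therefore carries an action of $\fc$, compatible with that of $\GL(X) \times \tU(A_0) \times \tU(B)$.
Hence it is the space of compactly supported sections of an equivariant sheaf on the dual space $\Hom(X,B)$; see \cite{bz}.
Up to a power of $|\det_X|$, its fiber $J_\xi$ at $\xi$ is $\F_{S_{a-1},f'}$, where
\[ f' = f + \xi. \]
Here $\xi$ is regarded as the element of $\fg^e$ which maps the lowest weight space of $X \otimes \bS_p$ to the highest weight space of $B \otimes \bS_q$, extended by skew-adjointness.
We let $J^l$ be the space of sections supported on the open set where $\dim \ker \xi \le l$.

\subsection{The fibers}

Nothing enters for $a-1 < t < a$. So $\F_{S_{a-1},f'} \cong \F_{S_a,f',\fa^-}$, and $f'$ is homogeneous of weight $-2$ for $S_a$.
If $Y = \xi(X)$ is not totally isotropic, then $f'^{2p+q-1} \ne 0$. As $2p+q-1 \ge a$, Lemma \ref{l:vanish} gives $J_\xi = 0$.

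Suppose that $Y$ is totally isotropic. Write $X = X_0 \oplus X_1$ with $X_0 = \ker \xi$, and $B = Y \oplus B_0 \oplus Y^*$.
Under $f'$, the isotropic subspace $X_1 \otimes \bS_p \oplus Y \otimes \bS_q$ becomes $X_1 \otimes \bS_a$.
Thus $f'$ belongs to a triple $\gamma' = (e',h',f')$ with decomposition
\[ \VV = (X_1 \oplus X_1^*) \otimes \bS_a \ \oplus\ (X_0 \oplus A_0 \oplus X_0^*) \otimes \bS_p \ \oplus\ B_0 \otimes \bS_q. \]
Let $Z_1$ and $Z_0$ be the gradings attached to $X_1 \otimes \bS_a$ and $X_0 \otimes \bS_p$ in the same way as $Z$. Then
\[ S_a = h' + pZ_1 + aZ_0. \]
The components of $\fg^{f'}$ which involve $X_0$ or $X_1$ as a target are listed below, with their weights for $h' + t_1 Z_1 + t_0 Z_0$. We omit $\Hom(X_0,X_0)$, $\Hom(X_1,X_1)$ and $\Hom(X_0,X_1)$, whose weights will always be $\le 0$.
\begin{equation} \label{e:table}
\begin{array}{l|c|c}
\text{component} & \text{type} & \text{weight} \\ \hline
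\Herm(X_1^*,X_1) & (a,a,i) & 2t_1 - 2i \\
\Hom(A_0,X_1) & (p,a,i) & t_1 - q - 2i \\
\Hom(B_0,X_1) & (q,a,i) & t_1 - p - 2i \\
\Herm(X_0^*,X_0) & (p,p,i) & 2t_0 - 2i \\
\Hom(A_0,X_0) & (p,p,i) & t_0 - 2i \\
\Hom(B_0,X_0) & (q,p,0) & t_0 - a + 2 \\
\Hom(X_1,X_0) & (a,p,i) & t_0 - t_1 - q - 2i \\
\Hom(X_1^*,X_0) & (a,p,i) & t_0 + t_1 - q - 2i
\end{array}
\end{equation}

\begin{lem} \label{l:fiber}
Put $s = n_B + (p-1)k + \lfloor p/2 \rfloor n_0$. Then
\[ J_\xi \cong \F_{S_a,f'} \otimes |\det\nolimits_X|^{s/2} \]
as representations of $\GL(X_0) \times \GL(X_1) \times \tU(A_0) \times \tU(B_0)$, where $\GL(X_1)$ acts simultaneously on $X_1$ and $Y$.
\end{lem}

\begin{proof}
Let $\fr'$ be the radical of $\fg_1 = \fg_1(S_a)$ for the form given by $f'$. Setting $(t_1,t_0) = (p,a)$ in \eqref{e:table}, we see that $\fr' = 0$ if $p$ is odd. If $p$ is even, then $\fr'$ consists of one long copy each of $\Hom(A_0,X_0)$ and $\Hom(A_0,X_1)$.
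Similarly, $\fg^f \cap \fg_1$ is zero if $p$ is odd, and is $\fq_{p/2}$ if $p$ is even.

The form given by $f$ pairs the $Z$-weights $i$ and $-i$, and that given by $\xi$ pairs $i$ and $1-i$.
Hence $(\fa^-)^\perp$ contains the part $\fg_1^-$ of negative $Z$-weight, and for any other element of $(\fa^-)^\perp$, the component of highest $Z$-weight lies in $\fg^f$. The latter also holds for any nonzero element of $\fr'$, so that $\fa^- \cap \fr' = 0$.

It follows that $(\fa^-)^\perp/\fg_1^-$ embeds in $\fg^f \cap \fg_1$, compatibly with $Z_0 + Z_1$.
This grading commutes with $f'$ and has the single weight $1$ on $\fg^f \cap \fg_1$. So $(\fa^-)^\perp$ is isotropic, i.e.~it is contained in $(\fa^-)^{\perp\perp} = \fa^- \oplus \fr'$.

By (a) and (b) of \S\ref{ss:deg}, the twisted coinvariants of $\F_{S_a,f',\fa^-}$ under $\fr'$ are thus the modules $\F_{S_a,f'+\xi'} \otimes \Delta_{\fr'}^{1/2}$.
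They vanish for nontrivial characters, by Lemma \ref{l:long} applied to $\gamma'$, $S_a$ and $Z_0 + Z_1$. So $\fr'$ acts trivially.
Finally, the moduli of $\fc$, of the $\fp_i$ with $1 \le i < p$, and of the $\fq_i$ with $1 \le i \le p/2$ have product $|\det|^s$.
\end{proof}

\subsection{Injective maps}

Let $X_0 = 0$. We pass from $h'$ to $S_a = h' + pZ_1$.
By \eqref{e:table}, the components which enter are $p$ copies of $\Herm(X^*,X)$ and $\lfloor p/2 \rfloor$ copies of $\Hom(A_0,X)$. All of them are long. Since $s - pk - \lfloor p/2 \rfloor n_0 = n_B - k$, we obtain
\[ J_\xi \cong \F_{\gamma'}(\Omega_\VV) \otimes |\det|^{(n_B-k)/2}. \]
By Propositions \ref{p:stages} and \ref{p:descent}, $\F_{\gamma'}(\Omega_\VV)$ is the untwisted kernel for $(A_0,B_0)$, with $\GL(X)$ acting by $(\det \tau) \circ \det$.
This character is cancelled by the twist $(\det \tau)(z_V)^{-1}$.
So the fiber is $\K_{A_0,B_0}$, and $\GL(X) \cong \GL(Y)$ acts on it by $|\det|^{(n_B-k)/2}$, which is the square root of the modulus character of $P(Y)$.

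The unipotent radical of $P(Y)$ acts trivially on $J_\xi$, because it is contracted by a central element of $\GL(Y)$ which acts by a scalar.
By Witt's theorem, the injective maps with totally isotropic image form one orbit under $\GL(X) \times \tU(B)$, with stabilizer isomorphic to $P(Y)$.
This proves (i).

\subsection{Completion of the proof}

Let $\dim X_0 = l \ge 1$. We keep $t_1 = p$ and let $t_0$ increase from $a$.
By \eqref{e:table}, the components which enter are $p - 1 - \lfloor p/2 \rfloor$ copies of $\Hom(A_0,X_0)$ and $p$ copies of $\Hom(X_1,X_0)$. Again all of them are long.

For $t_0 \gg 0$, the functor is $J_{X_0 \otimes \bS_p}$ followed by a degenerate Whittaker functor for the Levi subgroup.
By Lemma \ref{l:jomega}, it vanishes on $\Omega_\VV$ unless $a \mid pl$, i.e.~$a \mid l$.
In that case, the center of $\GL(X_0)$ acts on $J_\xi$ by a character, and twice its exponent is
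\[ s + (p - 1 - \lfloor p/2 \rfloor) n_0 + p(k-l) - p(N - pl/a). \]
Put $b' = b(A,B)$. Then $n_0 = n_A - 2k$, $n_B = n_A + ab'$ and $N = n_A + qb'$, so this equals
\[ (k-l) + (a - pq) \, b' + \bigl(p^2 - (p-1)a\bigr) \, l/a = (k-l) + 2e(l). \]
By contraction, $\Hom(X_1,X_0) \subset \GL(X)$ acts trivially on $J_\xi$.
Now map the set of $\xi$ with $\dim \ker \xi = l$ to the Grassmannian by $\xi \mapsto \ker \xi$.
This exhibits $J^l/J^{l-1}$ as parabolically induced from the stabilizer of $X_0$, and the term $k-l$ accounts for the normalization of induction. This proves (ii).

Finally, take $\xi = 0$ and $j = pk/a$. The same computation shows that $J_0$ is a real twist of $T_k \otimes \K_{A_0,B}$.
Here $T_k$ is the generalized Whittaker module of $\zeta_j$ for the nilpotent element $f$ on $X \otimes \bS_p$, twisted by $(\det \tau)^{-1} \circ \det$ if $A = V$.
For $A = W$, we have $p = 1$ and $T_k = \zeta_{k/a}$.
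This proves (iii), and completes the proof of Theorem \ref{t:kudla}.

\section{\textbf{Nontempered case}}

Theorem \ref{t:main} is now known for tempered representations, and it remains to pass to Langlands quotients.
Let $b \in \{0,1\}$, and let $\pi$ be the unique irreducible quotient of a standard module
\[ \rho^1_{s_1} \times \dots \times \rho^l_{s_l} \rtimes \pi_0, \qquad s_1 > \dots > s_l > 0, \]
where the $\rho^i$ and $\pi_0$ are irreducible and tempered.
By Corollary \ref{c:ind} and right exactness, $\Theta_{V,W}(\pi)$ is a quotient of
\begin{equation} \label{e:std}
\rho^1_{s_1} \times \dots \times \rho^l_{s_l} \rtimes \Theta_{V_0,W_0}(\pi_0).
\end{equation}
The space $W_0$ fails to exist only if $b = 0$, $V_0 = 0$ and $\epsilon(W) = -1$. The lift is then zero, as $(\mathrm{P1})_\tau$ asserts.
In all cases, by \S\ref{s:seesaw}, the representation \eqref{e:std} is either zero or a standard module.

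Suppose that $\pi_0' = \Theta_{V_0,W_0}(\pi_0)$ is nonzero. Since $b(W,V) \ge -1$ and $s_i > 0$, Corollary \ref{c:ind} also gives
\[ \Theta_{W,V}\bigl( (\rho^1)^c_{s_1} \times \dots \times (\rho^l)^c_{s_l} \rtimes \pi_0'^\vee \bigr) \cong (\rho^1)^c_{s_1} \times \dots \times (\rho^l)^c_{s_l} \rtimes \Theta_{W_0,V_0}(\pi_0'^\vee). \]
As $\Theta_{W_0,V_0}(\pi_0'^\vee)$ surjects onto $\pi_0^\vee$, the right-hand side surjects onto the standard module of $\pi^\vee$, and hence onto $\pi^\vee$.
So $\pi^\vee$ is a quotient of $\K_{V,W}$ as a representation of $\tU(V)$, which means that $\Theta_{V,W}(\pi) \ne 0$.

Thus $\Theta_{V,W}(\pi)$ is nonzero exactly when $\Theta_{V_0,W_0}(\pi_0)$ is. It then has finite length, and its maximal semisimple quotient is the Langlands quotient of \eqref{e:std}.
Passing from $\pi_0$ to $\pi$ changes neither the component group, nor its character, nor the root numbers in $(\mathrm{P1})_\tau$.
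This completes the proof of Theorem \ref{t:main}.

\begin{thebibliography}{99}

\bibitem{agrs}
A.~Aizenbud, D.~Gourevitch, S.~Rallis, and G.~Schiffmann,
\emph{Multiplicity one theorems},
Ann. of Math. \textbf{172} (2010), 1407--1434.

\bibitem{atobe}
H.~Atobe,
\emph{A theory of Miyawaki liftings: the Hilbert--Siegel case},
Math. Ann. \textbf{376} (2020), 1467--1535.

\bibitem{ag}
H.~Atobe and W.~T.~Gan,
\emph{Local theta correspondence of tempered representations and Langlands parameters},
Invent. Math. \textbf{210} (2017), 341--415.

\bibitem{agikms}
H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, and S.~W.~Shin,
\emph{Local intertwining relations and co-tempered $A$-packets of classical groups},
\texttt{arXiv:2410.13504}.

\bibitem{ak}
H.~Atobe and H.~Kojima,
\emph{On the Miyawaki lifts of hermitian modular forms},
J. Number Theory \textbf{185} (2018), 281--318.

\bibitem{bernstein}
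J.~N.~Bernstein,
\emph{Le ``centre'' de Bernstein},
Representations of reductive groups over a local field, pp.~1--32, Hermann, 1984.

\bibitem{bz}
I.~N.~Bernstein and A.~V.~Zelevinsky,
\emph{Representations of the group $\GL(n,F)$, where $F$ is a local non-Archimedean field},
Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem{bp1}
R.~Beuzart-Plessis,
\emph{Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires},
Compos. Math. \textbf{151} (2015), 1309--1371.

\bibitem{bp2}
\bysame,
\emph{La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires},
M\'em. Soc. Math. Fr. \textbf{149} (2016).

\bibitem{ggp}
W.~T.~Gan, B.~H.~Gross, and D.~Prasad,
\emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups},
Ast\'erisque \textbf{346} (2012), 1--109.

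\bibitem{gi0}
W.~T.~Gan and A.~Ichino,
\emph{Formal degrees and local theta correspondence},
Invent. Math. \textbf{195} (2014), 509--672.

\bibitem{gi}
\bysame,
\emph{The Gross--Prasad conjecture and local theta correspondence},
Invent. Math. \textbf{206} (2016), 705--799.

\bibitem{gs}
W.~T.~Gan and G.~Savin,
\emph{Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence},
Compos. Math. \textbf{148} (2012), 1655--1694.

\bibitem{gt}
W.~T.~Gan and S.~Takeda,
\emph{A proof of the Howe duality conjecture},
J. Amer. Math. Soc. \textbf{29} (2016), 473--493.

\bibitem{g}
D.~Ginzburg,
\emph{Endoscopic lifting in classical groups and poles of tensor $L$-functions},
Duke Math. J. \textbf{141} (2008), 447--503.

\bibitem{gjs}
D.~Ginzburg, D.~Jiang, and D.~Soudry,
\emph{On correspondences between certain automorphic forms on $\mathrm{Sp}_{4n}$ and $\widetilde{\mathrm{Sp}}_{2n}$},
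Israel J. Math. \textbf{192} (2012), 951--1007.

\bibitem{grs}
D.~Ginzburg, S.~Rallis, and D.~Soudry,
\emph{The descent map from automorphic representations of $\GL(n)$ to classical groups},
World Scientific, 2011.

\bibitem{ggs1}
R.~Gomez, D.~Gourevitch, and S.~Sahi,
\emph{Generalized and degenerate Whittaker models},
Compos. Math. \textbf{153} (2017), 223--256.

\bibitem{ggs2}
\bysame,
\emph{Whittaker supports for representations of reductive groups},
Ann. Inst. Fourier \textbf{71} (2021), 239--286.

\bibitem{hks}
M.~Harris, S.~S.~Kudla, and W.~J.~Sweet,~Jr.,
\emph{Theta dichotomy for unitary groups},
J. Amer. Math. Soc. \textbf{9} (1996), 941--1004.

\bibitem{ikeda}
T.~Ikeda,
\emph{Pullback of the lifting of elliptic cusp forms and Miyawaki's conjecture},
Duke Math. J. \textbf{131} (2006), 469--497.

\bibitem{j}
D.~Jiang,
\emph{Automorphic integral transforms for classical groups I: endoscopy correspondences},
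Contemp. Math. \textbf{614}, pp.~179--242, Amer. Math. Soc., 2014.

\bibitem{ka}
T.~Kaletha,
\emph{Genericity and contragredience in the local Langlands correspondence},
Algebra Number Theory \textbf{7} (2013), 2447--2474.

\bibitem{kmsw}
T.~Kaletha, A.~M\'inguez, S.~W.~Shin, and P.-J.~White,
\emph{Endoscopic classification of representations: inner forms of unitary groups},
\texttt{arXiv:1409.3731}.

\bibitem{kudla}
S.~S.~Kudla,
\emph{On the local theta-correspondence},
Invent. Math. \textbf{83} (1986), 229--255.

\bibitem{k}
\bysame,
\emph{Splitting metaplectic covers of dual reductive pairs},
Israel J. Math. \textbf{87} (1994), 361--401.

\bibitem{m1}
C.~M{\oe}glin,
\emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques},
Pacific J. Math. \textbf{233} (2007), 159--204.

\bibitem{m2}
\bysame,
\emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands},
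Contemp. Math. \textbf{614}, pp.~295--336, Amer. Math. Soc., 2014.

\bibitem{mw}
C.~M{\oe}glin and J.-L.~Waldspurger,
\emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques},
Math. Z. \textbf{196} (1987), 427--452.

\bibitem{mok}
C.~P.~Mok,
\emph{Endoscopic classification of representations of quasi-split unitary groups},
Mem. Amer. Math. Soc. \textbf{235} (2015), no.~1108.

\bibitem{ms}
G.~Mui\'c and G.~Savin,
\emph{Symplectic-orthogonal theta lifts of generic discrete series},
Duke Math. J. \textbf{101} (2000), 317--333.

\bibitem{p1}
D.~Prasad,
\emph{On the local Howe duality correspondence},
Int. Math. Res. Not. (1993), 279--287.

\bibitem{p2}
\bysame,
\emph{Theta correspondence for unitary groups},
Pacific J. Math. \textbf{194} (2000), 427--438.

\bibitem{sun}
B.~Sun,
\emph{Multiplicity one theorems for Fourier--Jacobi models},
Amer. J. Math. \textbf{134} (2012), 1655--1678.

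\bibitem{varma}
S.~Varma,
\emph{On a result of Moeglin and Waldspurger in residual characteristic $2$},
Math. Z. \textbf{277} (2014), 1027--1048.

\bibitem{w}
J.-L.~Waldspurger,
\emph{D\'emonstration d'une conjecture de dualit\'e de Howe dans le cas $p$-adique, $p \ne 2$},
Israel Math. Conf. Proc. \textbf{2}, pp.~267--324, Weizmann, 1990.

\bibitem{w0}
\bysame,
\emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)},
J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\end{thebibliography}
\end{document}
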